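\documentclass[reqno,12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=3cm]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\Leg}{\mathcal{L}}
\newcommand{\uLeg}{\widetilde{\mathcal{L}}}
\newcommand{\dspec}{\mathrm{d}_{\mathrm{spec}}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{questions}[thm]{Questions}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{Returning Geodesics without a Common Return Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53C22, 53D10, 53D25}
\keywords{Geodesic loops, $Z^x$-manifolds, Bott-Samelson theorem, Legendrian spectral distance, Reeb chords}

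\begin{abstract}
We answer a question from Besse's book in the negative. In every dimension at least $3$, there is a smooth closed Riemannian manifold with a point $x$ such that all geodesics issued from $x$ come back to $x$, but not at a common time. In one example each of them is back at time $4\pi$ or $6\pi$. Using the Legendrian spectral distance and its flat charts, we then show that bounded return times force the wave front of $x$ to be limit periodic. For bounded return times, we deduce the Bott-Samelson theorem and, on surfaces, the existence of a common return time.
\end{abstract}

\maketitle

\section{Introduction}

Let $(N,g)$ be a complete connected Riemannian manifold of dimension $n\geq2$ and let $x\in N$. Metrics are $C^\infty$ and geodesics have unit speed. In the terminology of Besse \cite[Chapter 7]{Besse}, $(N,g)$ is a \emph{$Z^x$-manifold} if every geodesic issued from $x$ comes back to $x$. It is a \emph{$Y^x_l$-manifold} if all these geodesics are at $x$ at the same time $l>0$. The topological theory of Bott, Samelson and B\'erard-Bergery \cite{Bott,Samelson,BB} requires the second condition. Whether the first condition implies the second, for some $l$, was asked in 1978 \cite[Question 7.70]{Besse}. A positive answer would be a pointed version of Wadsley's theorem \cite{Wadsley}, by which the geodesics of a manifold have a common period as soon as they are all closed.

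To our knowledge the question has remained open, and the strongest results are due to Bauermeister \cite{Bau}. He proved that the answer is positive for real analytic metrics, and that a $Z^x$-manifold with bounded return times is closed with finite fundamental group. He also conjectured a contact analogue of his results.

In this article we show that the answer is negative in every dimension $n\geq3$ (Section~\ref{intro:ex}). We then describe what remains true when the return times are bounded (Section~\ref{intro:lp}). The second part uses the Legendrian spectral distance and its flat charts, found by Allais and Arlove \cite{AA2}.

\subsection{Common return times}\label{intro:ex}

\begin{thm}\label{thm:main}
Let $(N,g_0)$ be a closed connected Riemannian manifold of dimension $n\geq3$ whose geodesics are all simple closed curves of length $2\pi$, and let $x\in N$. Every $C^\infty$-neighborhood of $g_0$ contains metrics $g_1$ and $g_2$ with the following properties.
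\begin{enumerate}
\item Every $g_1$-geodesic $\gamma$ with $\gamma(0)=x$ satisfies $\gamma(4\pi)=x$ or $\gamma(6\pi)=x$, but $(N,g_1)$ is not a $Y^x_l$-manifold for any $l>0$.
\item Every $g_2$-geodesic issued from $x$ comes back to $x$, but the times of first return are unbounded.
\end{enumerate}
\end{thm}

The theorem applies to the round sphere $S^n$ and, after rescaling, to all compact rank one symmetric spaces of dimension at least $3$.

\subsection{Limit periodicity}\label{intro:lp}

Let $(M,\ker\alpha)$ be a contact manifold whose Reeb flow $(\phi_t)$ is complete, and let $\Lambda\subset M$ be a closed connected Legendrian submanifold. We write $\Lambda_t:=\phi_t(\Lambda)$. We denote by $\Leg$ the Legendrian isotopy class of $\Lambda$ and by $\uLeg$ its universal cover.

\begin{definition}
The Legendrian $\Lambda$ has \emph{bounded returns} if there is $T>0$ such that every $z\in\Lambda$ satisfies $\phi_t(z)\in\Lambda$ for some $t\in(0,T]$.
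\end{definition}

The main example is a fiber $\Lambda=S^*_xN$ of the unit cotangent bundle, with the geodesic flow. In this case $\uLeg$ is orderable (see Section~\ref{sec:prelim}) by a theorem of Chernov and Nemirovski \cite{CN2}. The $Y^x_l$ condition reads $\Lambda_l=\Lambda$, and the next statement is the substitute for it.

\begin{thm}\label{thm:lp}
If $\Lambda$ has bounded returns and $\uLeg$ is orderable, there is $l>0$ such that
\[
\Lambda_{p\,k!\,l}\longrightarrow\Lambda\qquad\text{as }k\to\infty
\]
in the $C^\infty$-topology, uniformly in $p\in\Z$.
\end{thm}

In particular $(N,g_1)$ refocuses arbitrarily close to $x$. It is thus a $Y^x$-manifold in the sense of Chernov, Kinlaw and Sadykov \cite{CKS} without being a $Y^x_l$-manifold. Theorem~\ref{thm:lp} also extends Bauermeister's topological theorem to Reeb flows and adds the cohomological conclusion of Bott and Samelson.

\begin{cor}\label{cor:BS}
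Under the assumptions of Theorem~\ref{thm:lp}, there is a positive Legendrian isotopy from $\Lambda$ to itself.

In particular, let $N$ be a connected manifold of dimension at least $2$. If a fiber of $S^*N$ has bounded returns for some complete Reeb flow of the standard contact structure, then $N$ is closed, $\pi_1(N)$ is finite, and the integral cohomology ring of the universal cover of $N$ is generated by one element.
\end{cor}

\begin{proof}
By Theorem~\ref{thm:lp} there is $t>0$ such that, in a Weinstein neighborhood of $\Lambda$, the Legendrian $\Lambda_{-t}$ is the $1$-jet $j^1f$ of a function with $\max|f|<t$. The isotopy $s\mapsto\phi_{st}(j^1(sf))$, $s\in[0,1]$, goes from $\Lambda$ to $\Lambda$, and its Hamiltonian is $t+f>0$.

If a fiber of $S^*N$ is joined to itself by a positive Legendrian isotopy, then $N$ is closed with finite fundamental group \cite{CN1}, and the integral cohomology ring of its universal cover has one generator \cite{FLS,Dah}.
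\end{proof}

Finally, the phenomenon of Theorem~\ref{thm:main}(1) does not occur on surfaces.

\begin{thm}\label{thm:surf}
Under the assumptions of Theorem~\ref{thm:lp}, if $\dim M=3$ then $\Lambda_l=\Lambda$ for some $l>0$. In particular a $Z^x$-surface with bounded return times is a $Y^x_l$-manifold.
\end{thm}

We do not treat surfaces with unbounded return times (see Questions~\ref{questions}).

\subsection{Discussion}

We first recall a fact from \cite{AA2}. The Legendrians $C^1$-close to $\Lambda$ are functions on $\Lambda$, their short Reeb chords are critical points, and their spectral distance is the uniform distance. The Reeb flow preserves the spectral distance. So two nearby fronts that differ by a bump of a given height keep differing by that height: bumps can be moved around, but they cannot fade. This is the mechanism of Theorems~\ref{thm:lp} and~\ref{thm:surf}.

It is also consistent with the shape of our counterexamples, which consist of longer and longer cycles of smaller and smaller bumps. A circle has no room for cycles of different lengths, while a sphere of dimension at least $2$ has. The examples are checked by hand, without spectral selectors.

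The difficulty is to realize this picture by a Riemannian metric rather than by an arbitrary Reeb flow. A single field of geodesics can be steered freely, as in Weinstein's pointed Blaschke metrics \cite[Appendix C]{Besse} and in the work of Gluck and Singer \cite{GS}. Bialy \cite{Bialy} steers several fields by prescribing solutions of the eikonal equation and solving for the metric. We follow the same principle, but our two fields coincide on a large set, where the two equations become dependent. We get around this with the classical coordinates given by the half-sum and the half-difference of two distance functions.

Corollary~\ref{cor:BS} produces a positive loop from many Reeb chords. For results in the opposite direction, see \cite{AA1,She}.

\subsection*{Organization of the article}
Section~\ref{sec:prelim} recalls what we need about the spectral distance. Section~\ref{sec:main}, which is independent of it, contains the proof of Theorem~\ref{thm:main}. Theorem~\ref{thm:lp} is proved in Section~\ref{sec:lp} and Theorem~\ref{thm:surf} in Section~\ref{sec:surf}.

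\section{Preliminaries}\label{sec:prelim}

\subsection{Conventions}\label{ssec:conv}

The Hamiltonian of a Legendrian isotopy parametrized by $(j_s)$ is $\alpha(\partial_sj_s)$. The isotopy is positive, or non-negative, if its Hamiltonian is. For $L,L'\in\uLeg$ one writes $L\preceq L'$ if a non-negative isotopy goes from $L$ to $L'$. The space $\uLeg$ is \emph{orderable} if this relation is antisymmetric.

By Weinstein's theorem there is $\tau>0$ such that a neighborhood of $\Lambda$ is identified with
\[
\{(q,\xi,z)\in T^*\Lambda\times\R\ |\ |\xi|<\tau,\ |z|<2\tau\},\qquad \alpha=\ud z-\xi\cdot\ud q,
\]
where $\Lambda$ is the zero section. The Reeb flow is then the translation in $z$. For a function $f$ with $|f|<\tau/2$ and $|\ud f|<\tau/2$, we denote by $\Phi(f)\in\Leg$ the graph of its $1$-jet $j^1f$. Every Legendrian $C^1$-close to $\Lambda$ has this form.

A Reeb segment of length less than $\tau$ which starts on $\Phi(h)$ stays in the neighborhood. Hence the Reeb chords from $\Phi(h)$ to $\Phi(f)$ with signed length in $(-\tau,\tau)$ correspond to the critical points of $f-h$, and their lengths are the critical values. In particular $\Phi(f)$ has no chord to itself with length in $(0,\tau)$. The same is true of every $\Lambda_t$, whose chords have the same lengths as those of $\Lambda$.

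\subsection{The spectral distance}

Assume that $\uLeg$ is orderable. For $L,L'\in\uLeg$ set
\begin{gather*}
\ell_+(L,L'):=\inf\{t\ |\ L\preceq\phi_tL'\},\qquad
\ell_-(L,L'):=\sup\{t\ |\ \phi_tL'\preceq L\},\\
\dspec:=\max\{\ell_+,-\ell_-\}.
\end{gather*}
This function was introduced in \cite{AA1,Nak}. Let $\Pi:\uLeg\to\Leg$ be the covering map.

\begin{thm}[Allais-Arlove \cite{AA1,AA2}]\label{thm:AA}
The function $\dspec$ is a pseudo-distance on $\uLeg$ with the following properties.
\begin{enumerate}
\item (non-degeneracy) If $\dspec(L,L')=0$ then $\Pi L=\Pi L'$.
\item (spectrality) $\dspec(L,L')=|t|$ for some $t$ such that $\Pi L\cap\phi_t\Pi L'\neq\emptyset$.
\item (flatness) If $\widetilde\Phi$ is a continuous lift of $\Phi$, then $\dspec(\widetilde\Phi(f),\widetilde\Phi(h))=\max|f-h|$ for all $f,h$ in a $C^2$-neighborhood of $0$.
\end{enumerate}
\end{thm}

The class $\Leg$ itself will not be orderable in our situation, so we push the distance down. For $\Lambda',\Lambda''\in\Leg$ let
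\[
\delta(\Lambda',\Lambda''):=\inf\{\dspec(L',L'')\ |\ \Pi L'=\Lambda',\ \Pi L''=\Lambda''\}.
\]

\begin{lem}\label{lem:delta}
The function $\delta$ is a distance on $\Leg$, invariant under the Reeb flow. It satisfies $\delta(\Phi(f),\Phi(h))=\max|f-h|$ for $f,h$ sufficiently $C^2$-small, in a Weinstein chart centered at any element of $\Leg$. In particular it is $C^1$-continuous.
\end{lem}

\begin{proof}
The deck transformations and the lifted Reeb flow commute and preserve $\preceq$, so they preserve $\dspec$. Hence $\delta$ is a Reeb invariant pseudo-distance, and one may fix $L'$ in its definition.

By spectrality, two lifts of $\Phi(h)$ are at distance either $0$ or at least $\tau$. The formula for $\delta$ therefore follows from flatness as soon as $\max|f-h|<\tau/2$.

Suppose that $\delta(\Lambda',\Lambda'')=0$, and choose lifts with $\dspec(L',L''_i)\to0$. By the same dichotomy, applied to $\Lambda''$, we have $\dspec(L''_i,L''_j)=0$ for $i,j$ large. Thus $\dspec(L',L''_i)=0$ for $i$ large, and $\Lambda'=\Lambda''$ by non-degeneracy.
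\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

Let $\Sigma$ be the unit sphere of $T_xN$ and let $(r,\theta)\in\R_{>0}\times\Sigma$ be the polar coordinates of $g_0$ at $x$. Choose $\rho>0$ such that $4\rho$ is less than the injectivity radius. Since the geodesics are simple and $\Sigma$ is compact, we can take $\rho$ so small that a geodesic issued from $x$ lies in $\{r\leq4\rho\}$ only at the times $t\in[-4\rho,4\rho]+2\pi\Z$. Fix an open ball $D\subset\Sigma$ with $\overline D\cap-\overline D=\emptyset$, and set
\[
A:=\{\rho\leq r\leq3\rho\},\qquad A_D:=A\cap\{\theta\in D\}.
\]
We will change the metric only in the interior of $A_D$.

Given a metric on $A$, we call \emph{eikonal} a function $S:A\to\R$ whose gradient has norm $1$ and satisfies $\ud r(\nabla S)>0$. A \emph{ray} of $S$ is a maximal gradient line $c$, parametrized so that $S(c(t))=t$. Rays are geodesics, and they cross $A$ from the inner to the outer boundary. For $g_0$, each ray extends to a $2\pi$-periodic geodesic of $N$.

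\begin{definition}
Let $w$ be a function and $Y$ a vector field on $\Sigma$, both smooth and compactly supported in $D$. Let $(v_s)$ be the flow of $Y$ and $v:=v_1$. The pair $(w,Y)$ is \emph{admissible} if $|w\circ v|=|w|$ and if $\ud w$ vanishes at every zero of $w$.
\end{definition}

Fix an admissible pair and set $w_p:=w\circ v^{-p}$ for $p\in\Z$. Near a point where $w\neq0$ we have $w_p=w$ or $w_p=-w$, and at a zero of $w$ both differentials vanish. Hence
\begin{equation}\label{eq:pm}
\ud w_p=\pm\,\ud w\quad\text{at every point of }\Sigma,
\end{equation}
with a sign that depends on the point. In the next three lemmata, $w$ and $Y$ are assumed sufficiently $C^\infty$-small.

\begin{lem}\label{lem:coord}
There are coordinates $(m,y):A\to\R\times\Sigma$ in which $r=m-w(y)$ and the dual metric of $g_0$ is
\begin{equation}\label{eq:g0}
g_0^*=\big(1-\eta(\ud w,\ud w)\big)\,\partial_m\otimes\partial_m+\eta .
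\end{equation}
Here $w$ stands for $w(y)$, and $\eta$ is the dual metric of the level sets of $m$, seen as a tensor tangent to them. These coordinates tend to $(r,\theta)$ as $w\to0$, and they equal $(r,\theta)$ where $w(\theta)=0$. Moreover $y=\theta$ on $\{r=2\rho\}$.
\end{lem}

\begin{proof}
The method of characteristics gives a $g_0$-eikonal $S$ with $S=2\rho+2w(\theta)$ on $\{r=2\rho\}$, and $S\to r$ in the $C^\infty$-topology as $w\to0$. Set $m:=(r+S)/2$. Each gradient line of $m$ crosses $A$ and meets $\{r=2\rho\}$ once. We define $y$ along this line as the angular coordinate of the intersection point. Then $(m,y)$ is close to $(r,\theta)$, hence an embedding. If $w(\theta)=0$ then $\ud w(\theta)=0$, so the radial segment over $\theta$ is a characteristic along which $S=r$ and $\ud S=\ud r$. Thus $(m,y)=(r,\theta)$ along it.

Since $\langle\ud S+\ud r,\ud S-\ud r\rangle=0$, the function $(S-r)/2$ is constant along the gradient lines of $m$. It therefore equals $w(y)$, which gives $r=m-w(y)$. The vector $\partial_m$ is orthogonal to the level sets of $m$, so $g_0^*=|\ud m|^2\,\partial_m\otimes\partial_m+\eta$. Finally $1=|\ud r|^2=|\ud m|^2+\eta(\ud w,\ud w)$.
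\end{proof}

Note that $A_D=\{y\in D\}$. By \eqref{eq:pm} and \eqref{eq:g0}, every function $m-w_p(y)$ is a $g_0$-eikonal. We now build a metric which turns each of these eikonals into the next one.

Fix a smooth function $\chi:\R\to[0,1]$, equal to $0$ on $(-\infty,3\rho/2]$ and to $1$ on $[5\rho/2,\infty)$. On $A$ define
\[
\hat y:=v_{-\chi(m)}(y),\qquad \hat w_p:=w_p(\hat y),\qquad X:=\partial_m+\chi'(m)Y,
\]
so that $\hat y$ is constant along $X$, and set
\begin{equation}\label{eq:g}
g^*:=\big(1-\eta(\ud\hat w_0,\ud\hat w_0)\big)\,X\otimes X+\eta .
\end{equation}

\begin{lem}\label{lem:metric}
Formula \eqref{eq:g} defines a smooth metric $g$ on $N$, equal to $g_0$ outside a compact subset of the interior of $A_D$, and $g\to g_0$ as $(w,Y)\to0$. For every $p\in\Z$, the function $m-\hat w_p$ is a $g$-eikonal. It equals $m-w_p(y)$ near the inner boundary of $A$ and $m-w_{p+1}(y)$ near the outer boundary.
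\end{lem}

\begin{proof}
The tensor $g^*$ tends to $g_0^*$ as $(w,Y)\to0$, so it is positive definite. It equals $g_0^*$ where $m\leq3\rho/2$, and also where $y$ lies outside the supports of $w$ and $Y$. Where $m\geq5\rho/2$ we have $X=\partial_m$ and $\hat w_0=w_1(y)$, so $g^*=g_0^*$ there by \eqref{eq:pm}. Thus $g$ extends by $g_0$.

We have $\ud m(X)=1$, $\ud\hat w_p(X)=0$ and $\eta(\ud m,\cdot)=0$. Moreover $\ud\hat w_p=\pm\ud\hat w_0$ pointwise, by \eqref{eq:pm}. Therefore
\[
|\ud(m-\hat w_p)|_g^2=1-\eta(\ud\hat w_0,\ud\hat w_0)+\eta(\ud\hat w_p,\ud\hat w_p)=1 .
\]
The gradient of $m-\hat w_p$ is
\begin{equation}\label{eq:grad}
\big(1-\eta(\ud\hat w_0,\ud\hat w_0)\big)X-\eta(\ud\hat w_p,\cdot),
\end{equation}
which is close to $\partial_r$ uniformly in $p$. The last assertion follows from the definition of $\chi$.
\end{proof}

For $\theta\in\Sigma$, let $\gamma_\theta:\R\to N$ be the $g$-geodesic with $\gamma_\theta(0)=x$ and $\dot\gamma_\theta(0)=\theta$.

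\begin{lem}\label{lem:itinerary}
Let $\theta\in D$. There are intervals $J_p\subset(2\pi p-2\pi,2\pi p+\pi)$ containing $2\pi p$, for $p\in\Z$, such that $\gamma_\theta(t)\neq x$ for $t\notin\bigcup_pJ_p$ and:
\begin{enumerate}
\item if $w(v^p(\theta))=w(\theta)$, then $\gamma_\theta(2\pi p)=x$;
\item if $w(v^p(\theta))\neq w(\theta)$ and $\ud w(\theta)\neq0$, then $x\notin\gamma_\theta(J_p)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $C$ be the critical set of $w$. By \eqref{eq:pm} it is the critical set of every $w_p$, and it is invariant under $v$. Call \emph{cell} a point of $C$ or a connected component of $\Sigma\setminus C$. The map $v$ permutes the cells. Since $C$ contains the zeros of $w$, each $w_p$ has constant sign on each cell. A cell that meets $D$ is contained in $D$.

Where $\hat y\in C$, the gradient \eqref{eq:grad} equals $X$, which preserves $\hat y$. By uniqueness of integral curves, $\hat y$ stays in a single cell along any $g$-ray of $m-\hat w_p$. In the same way, $y$ stays in a single cell along any $g_0$-ray of $m-w_p(y)$.

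We define $g_0$-rays $c_p$ of $m-w_p(y)$ inductively. Let $c_0$ be the radial ray over $\theta$, which is a ray of $r=m-w(y)$. By Lemma~\ref{lem:metric}, the $g$-ray of $m-\hat w_p$ that coincides with $c_p$ near the inner boundary coincides near the outer boundary with a $g_0$-ray of $m-w_{p+1}(y)$. We call this ray $c_{p+1}$. The step can be reversed, so $c_p$ is defined for all $p\in\Z$. By the previous paragraph, $y\circ c_p$ takes values in the cell of $v^p(\theta)$. In particular $c_p$ lies in $A_D$.

Extend $c_p$ to a $2\pi$-periodic $g_0$-geodesic. We claim that it meets $A_D$ only along the original ray. The geodesics issued from $x$ in a direction of $\overline D$ meet $\overline{A_D}$ only along their outgoing radial segment, by the choice of $\rho$ and $D$, and they cross $\partial A$ transversally. The velocity of the ray $c_p$ is $\nabla(m\pm w)$, so $c_p$ is $C^1$-close to one of these geodesics, uniformly in $p$ and $\theta$. The claim follows by compactness.

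Consequently $c_p$ is a $g$-geodesic from the moment it leaves $A_D$ until it enters it again. So $\gamma_\theta$ alternates between crossings of $A_D$ and arcs of the geodesics $c_p$. The parametrizations match, because all rays are parametrized by their eikonals and each $c_p$ is $2\pi$-periodic. Thus $\gamma_\theta(t)=c_p(t)$ on an interval $J_p$ whose endpoints are close to $2\pi(p-1)+3\rho$ and $2\pi p+\rho$, and $\gamma_\theta(t)\in A_D$ between these intervals.

It remains to see when $c_p$ passes through $x$. On the cell of $v^p(\theta)$ we have either $w_p=w$ or $w_p=-w$, and $w_p(v^p(\theta))=w(\theta)$.

In case (1), we get $w_p=w$ and $\ud w_p=\ud w$ on this cell. Then $c_p$ is a ray of $m-w=r$, so $\gamma_\theta(2\pi p)=c_p(0)=x$.

In case (2), the cell is open, and on it $w_p=-w$ and $\ud w\neq0$. The velocity of the ray $c_p$ is $\nabla(m+w)=\partial_r+2\nabla w$, a unit vector close to $\partial_r$ and different from it. But a $g_0$-geodesic through $x$ is radial whenever it is in $A$. Hence $c_p$ misses $x$.
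\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose pairwise disjoint closed coordinate balls $B_i$, $i\geq1$, in a compact subset of $D$. Since $\dim\Sigma\geq2$, there is a vector field $Y_i$ supported in $B_i$ which generates, on a smaller concentric ball, a circle action by rotations with period $1$. Choose odd integers $3\leq k_1<k_2<\cdots$ so large that
\[
Y:=\sum_iY_i/k_i
\]
converges in the $C^\infty$-topology and is as small as we wish. On the smaller ball inside $B_i$, the map $v$ is a rotation of order $k_i$.

Pick a non-zero smooth function $\beta_i\geq0$ supported in this smaller ball, such that the functions $\beta_i\circ v^{-j}$, $j\in\Z/k_i$, have disjoint supports. Given signs $\epsilon_{i,j}\in\{\pm1\}$, set
\[
w:=\sum_ia_i\sum_{j\in\Z/k_i}\epsilon_{i,j}\,\beta_i\circ v^{-j},
\]
with $a_i>0$ so small that the series converges in the $C^\infty$-topology and $w$ is as small as we wish. We have $|w\circ v|=|w|$. At a zero of $w$, every term vanishes together with its differential, because $\beta_i\geq0$. So $(w,Y)$ is admissible, and Lemma~\ref{lem:metric} gives a metric $g$ arbitrarily close to $g_0$.

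If $\theta\notin D\cup-D$, then $\gamma_\theta$ is an unperturbed geodesic, which is at $x$ exactly at the times $2\pi\Z$. If $\theta\in-D$, we use $\gamma_\theta(t)=\gamma_{-\theta}(-t)$. It is thus enough to study $\theta\in D$ in both time directions. If $w(\theta)=0$, then $\gamma_\theta(2\pi p)=x$ for all $p$ by Lemma~\ref{lem:itinerary}. Otherwise $\beta_i(v^{-j}(\theta))>0$ for a unique pair $(i,j)$, and
\begin{equation}\label{eq:signs}
w(v^p(\theta))=w(\theta)\iff\epsilon_{i,j+p}=\epsilon_{i,j}.
\end{equation}
For every pair $(i,j)$, some of these directions $\theta$ satisfy $\ud w(\theta)\neq0$.

To obtain $g_1$, take $\epsilon_{i,j}=(-1)^j$ for $0\leq j<k_i$. Since $k_i$ is odd, the sign changes at every step around $\Z/k_i$ except one. Start from any $j$ and move in either direction. If neither of the first two steps is the exceptional one, the sign is restored after two steps. Otherwise it is restored after three. By \eqref{eq:signs} and Lemma~\ref{lem:itinerary}(1), every geodesic issued from $x$ is at $x$ at time $4\pi$ or $6\pi$.

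Suppose that $l>0$ is a common return time. The unperturbed geodesics show that $l=2\pi p$ for an integer $p\geq1$. Choose $i$ with $k_i>p$. The sequence $j\mapsto\epsilon_{i,j}$ has minimal period $k_i$, since it has a single exceptional step. So $\epsilon_{i,j+p}\neq\epsilon_{i,j}$ for some $j$. Lemma~\ref{lem:itinerary}(2) gives a direction $\theta$ with $\gamma_\theta(l)\neq x$, a contradiction.

To obtain $g_2$, take $\epsilon_{i,0}=-1$ and $\epsilon_{i,j}=1$ for $j\neq0$. By \eqref{eq:signs} with $p=\pm k_i$, all geodesics issued from $x$ return. If $\beta_i(\theta)>0$ and $\ud w(\theta)\neq0$, then Lemma~\ref{lem:itinerary}(2) applies for $0<p<k_i$. The first return time of $\gamma_\theta$ therefore exceeds $2\pi(k_i-1)$, which tends to infinity with $i$.
\end{proof}

\section{Limit periodicity of the fronts}\label{sec:lp}

In this section and the next, $\Lambda$ has bounded returns with bound $T$ and $\uLeg$ is orderable. The map
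\[
F:\Lambda\times\R\to M,\qquad F(q,s):=\phi_s(q),
\]
is an immersion with $F^*\alpha=\ud s$. It embeds $\Lambda\times J$ for every interval $J$ of length less than $\tau$. Let $K:=F(\Lambda\times[0,T])$. The forward orbit of a point of $\Lambda$ meets $\Lambda$ in every closed time interval of length $T$, so
\begin{equation}\label{eq:K}
\Lambda_t\subset K\qquad\text{for all }t\geq0 .
\end{equation}
The proof of Theorem~\ref{thm:lp} rests on two lemmata about the Legendrians contained in the compact set $K$.

\begin{lem}\label{lem:pin}
Let $\Delta_i\subset K$ be Legendrian discs which $C^1$-converge to a Legendrian disc $\Delta$, and let $z$ be an interior point of $\Delta$. For $i$ large, $\Delta_i$ contains a point $\phi_{\varepsilon_i}(z)$, with $\varepsilon_i\to0$.
\end{lem}

\begin{proof}
Let $d:=\dim\Lambda$, and let $\pi$ be the projection along the Reeb flow from a small flow box around $z$ to $\R^{2d}$, with $\pi(z)=0$. The point $z$ has finitely many preimages $(q_j,s_j)$ in $\Lambda\times[0,T]$. Near each of them, $\pi\circ F$ does not depend on $s$ and embeds a neighborhood of $q_j$ as a $d$-disc $P_j\ni0$. By compactness, $\pi$ maps a neighborhood of $z$ in $K$ into $\bigcup_jP_j$.

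Choose a $d$-dimensional subspace $V\subset\R^{2d}$ transverse at $0$ to $\pi(\Delta)$ and to every $P_j$. Then $0$ is isolated in $V\cap\bigcup_jP_j$. By transversality, for $i$ large there are points $z_i\in\Delta_i$ with $\pi(z_i)\in V$ and $z_i\to z$. Since $z_i\in K$, we get $\pi(z_i)=0$ for $i$ large.
\end{proof}

In the Weinstein chart this reads as follows.

\begin{cor}\label{cor:pin}
For every $q\in\Lambda$, the map $f\mapsto\ud f(q)$ is locally constant on $\{f\ |\ \Phi(f)\subset K\}$ for the $C^2$-topology. \qed
\end{cor}

\begin{lem}\label{lem:compact}
The closure $G$ of $\{\Lambda_t\ |\ t\geq0\}$ in $\Leg$ is compact for the $C^\infty$-topology, and its elements are contained in $K$.
\end{lem}

\begin{proof}
Write $[0,T]$ as a finite union of compact intervals $J$ of length less than $\tau$, and fix $t\geq0$. By \eqref{eq:K}, the closed sets $\Lambda_t\cap F(\Lambda\times J)$ cover $\Lambda_t$. So the union of their interiors is dense in $\Lambda_t$. On a connected component $W$ of one of these interiors, the coordinate $s$ satisfies $\ud s=\alpha=0$. Hence $W$ is an open subset of $\Lambda_s$ for some $s\in[0,T]$.

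Fix a Riemannian metric on $M$. By density, the second fundamental form of $\Lambda_t$ and each of its covariant derivatives are bounded by their maxima over the compact family $(\Lambda_s)_{s\in[0,T]}$. So there is $\kappa>0$ such that the intrinsic balls of radius $2\kappa$ in all the $\Lambda_t$, $t\geq0$, are graphs over their tangent spaces in normal coordinates, with uniform $C^k$-bounds for every $k$.

We claim that two points of $\Lambda_t$ at intrinsic distance at least $2\kappa$ are at a distance in $M$ which is bounded below by a positive constant independent of $t$. Otherwise there are times $t_i$ and disjoint intrinsic $\kappa$-balls $\Delta_i,\Delta_i'\subset\Lambda_{t_i}$ whose centers converge to the same point $z$. After extraction, both sequences converge smoothly to Legendrian discs centered at $z$. By Lemma~\ref{lem:pin}, $\Delta_i$ and $\Delta_i'$ contain points $\phi_{\varepsilon_i}(z)$ and $\phi_{\varepsilon'_i}(z)$ with $\varepsilon_i,\varepsilon_i'\to0$. These points are distinct. So $\Lambda_{t_i}$ has a chord with length in $(0,\tau)$, which is impossible.

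Thus, in every ball of $M$ of some fixed radius, $\Lambda_t$ is contained in a single graph with uniform bounds. By the Arzel\`a-Ascoli theorem, every sequence $(\Lambda_{t_i})$ has a subsequence which converges smoothly to a closed embedded Legendrian contained in $K$. Its terms are eventually $1$-jets over the limit, which therefore belongs to $\Leg$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lp}]
By Lemma~\ref{lem:delta}, $\delta$ is a continuous distance on the compact space $G$, so it defines the topology of $G$. For $t\geq0$, $\phi_t$ maps $G$ isometrically into itself. An isometric self-map of a compact metric space is onto, so $G$ contains $\Lambda_t$ for all $t\in\R$. Invariance of $\delta$ gives
\begin{gather*}
\delta(\Lambda_{s+t},\Lambda_{s'+t'})\leq\delta(\Lambda_s,\Lambda_{s'})+\delta(\Lambda_t,\Lambda_{t'}),\\
\delta(\Lambda_{-s},\Lambda_{-s'})=\delta(\Lambda_s,\Lambda_{s'}).
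\end{gather*}
Hence the addition of times extends by uniform continuity. It makes $G$ a compact abelian group with neutral element $\Lambda$, in which $t\mapsto\Lambda_t$ is a dense one-parameter subgroup.

Let $s\mapsto L_s$ be any continuous one-parameter subgroup of $G$. For small $s$ write $L_s=\Phi(f_s)$. By Corollary~\ref{cor:pin}, $s\mapsto\ud f_s(q)$ is locally constant for each $q$, hence zero. So $f_s$ is a constant $c(s)$ and $L_s=\Lambda_{c(s)}$. The function $c$ is continuous, and it is additive near $0$ because $\Lambda$ has no short chord. Thus $L_s=\Lambda_{as}$ for some $a\in\R$.

A character of $G$ is determined by its restriction $\Lambda_t\mapsto e^{2\pi i\nu t}$. So the dual group of $G$ is a subgroup $\Gamma\subset\R$ of frequencies $\nu$. By Pontryagin duality, the one-parameter subgroups of $G$ correspond to the homomorphisms $\Gamma\to\R$. We have just shown that these are all multiples of the inclusion. Therefore $\Gamma$ has rank at most one, that is $l\,\Gamma\subset\Q$ for some $l>0$.

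Each character is then trivial on $\{\Lambda_{p\,k!\,l}\ |\ p\in\Z\}$ for $k$ large. Since the characters define the topology of $G$, every neighborhood of $\Lambda$ contains this subgroup for $k$ large.
\end{proof}

\begin{rem}
The proof shows that $G$ is a circle or a solenoid, and that it is a circle exactly when there is a common return time. The metric $g_1$ of Theorem~\ref{thm:main} therefore gives a solenoid.
\end{rem}

\section{The case of surfaces}\label{sec:surf}

Assume now that $\dim M=3$, so that $\Lambda$ is a circle. Let $H_k$ be the closure in $G$ of the subgroup $\{\Lambda_{p\,k!\,l}\ |\ p\in\Z\}$. For $k$ large its elements lie in the Weinstein chart, and we regard them as functions on $\Lambda$. By Theorem~\ref{thm:lp} and Corollary~\ref{cor:pin}, the closed sets
\[
\{q\in\Lambda\ |\ f'(q)=0\text{ for all }f\in H_k\}
\]
cover $\Lambda$. By Baire's theorem they contain an arc for $k$ large.

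We fix such a $k$, with $k!\,l>\tau$, and rename $k!\,l$ as $l$. We write $H$ for the group $H_k$ and $E$ for the corresponding closed set. Since $0\in H$, the set $E$ consists of the points where all elements of $H$ have the same derivative. We are free to replace $l$ by a multiple, which shrinks $H$ and enlarges $E$.

The map $\psi:=\phi_l$ acts on $H$ as a translation with dense orbits. For $f\in H$ define a diffeomorphism $u_f$ of $\Lambda$ by
\[
\psi\big(j^1f(q)\big)=j^1(\psi f)\big(u_f(q)\big).
\]
The maps $\psi^{\pm1}$ send Reeb chords to Reeb chords of the same length. By Section~\ref{ssec:conv}, this gives the following property for $f,h\in H$.
\begin{itemize}
\item[$(\ast)$] The maps $u_f$ and $u_h$ agree on the critical set of $f-h$. They map it onto the critical set of $\psi f-\psi h$, and they preserve the critical values.
\end{itemize}
In particular all the $u_f$ agree on $E$ and preserve it. Since $E$ contains an arc, they all have the same effect on the orientation. After doubling $l$, they all preserve it.

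\begin{lem}\label{lem:fixed}
If $E\neq\Lambda$ then, after replacing $l$ by a multiple, some point of $E$ is fixed by all the $u_f$.
\end{lem}

\begin{proof}
The maps $u_f$ permute the components of $\Lambda\setminus E$, all in the same way. For such a component $J$ let
\[
\sigma(J):=\max_{f,h\in H}\Big(\max_{\overline J}(f-h)-\min_{\overline J}(f-h)\Big)>0 .
\]
The endpoints of $J$ are critical points of $f-h$, so the extrema above are critical values. By $(\ast)$, $\sigma$ is constant along the orbit of $J$. But $\sigma(J)$ is at most a constant times the length of $J$, so this orbit is finite. A power of $\psi$ therefore fixes $J$ and its endpoints.
\end{proof}

\begin{lem}\label{lem:envelope}
If some point of $E$ is fixed by all the $u_f$, then $E=\Lambda$.
\end{lem}

\begin{proof}
Cut $\Lambda$ at this point, so that the $u_f$ become increasing diffeomorphisms of $[0,1]$. Call \emph{gap} of a pair $(f,h)$ a component of $\{f'\neq h'\}$. By $(\ast)$, $u_f$ sends the gaps of $(f,h)$ onto those of $(\psi f,\psi h)$. It preserves the increment of $f-h$ over each gap, hence the sign of $f'-h'$ on it.

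Consider the sets where $f'$ touches the upper envelope of the derivatives,
\[
E_f:=\{q\ |\ f'(q)\geq h'(q)\text{ for all }h\in H\}.
\]
They cover $[0,1]$ since $H$ is compact, and the previous paragraph gives $u_f(E_f)=E_{\psi f}$. By $(\ast)$, setting $u(q):=u_f(q)$ for $q\in E_f$ defines a map $u:[0,1]\to[0,1]$. Its graph is closed, because $\{(f,q)\ |\ q\in E_f\}$ is compact. The same construction for $\psi^{-1}$ gives its inverse. As $u$ fixes $0$ and $1$, it is an increasing homeomorphism.

If $u(q)=q$, then $\{f\ |\ q\in E_f\}$ is closed, non-empty and $\psi$-invariant. It is therefore all of $H$, and $q\in E$.

Suppose that some $q$ is not in $E$, and choose $f$ with $q\in E_f$. Let $J=(a,b)$ be the component of $q$ in the complement of the fixed points of $u$. Then $a,b\in E$. The orbit $u^p(q)$ tends to $a$ in one time direction and to $b$ in the other.

Let $h\in H$, and suppose that $(f,h)$ has a gap contained in $(q,b)$. Then for every $p\in\Z$, the pair $(\psi^pf,\psi^ph)$ has a gap in $(u^p(q),b)$ with the same non-zero increment. This is impossible, since these intervals become arbitrarily short and the derivatives are bounded. For the same reason $(f,h)$ has no gap in $(a,q)$. So a gap of $(f,h)$ which meets $J$ contains $q$, and $f'>h'$ on it because $q\in E_f$.

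This shows that $J\subset E_f$. Since $u(J)=J$, we get $J\subset E_{\psi^pf}$ for all $p$. By density, $J\subset E_h$ for all $h\in H$. Hence $J\subset E$, contradicting $q\notin E$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:surf}]
By Lemmata~\ref{lem:fixed} and~\ref{lem:envelope} we may assume that $E=\Lambda$, so that all elements of $H$ are constant functions. Then $\Lambda_l=\Phi(c)=\Lambda_c$ for a constant $c$ with $|c|<\tau<l$. Thus $\Lambda_{l-c}=\Lambda$ with $l-c>0$.
\end{proof}

By Theorem~\ref{thm:main}(2), the return times of a $Z^x$-manifold need not be bounded. In that case \eqref{eq:K} is lost, and our arguments leave the following questions open.

\begin{questions}\label{questions}\
\begin{enumerate}
\item Are the first return times of a $Z^x$-surface always bounded?
\item Does the topological conclusion of Corollary~\ref{cor:BS} hold for every $Z^x$-manifold?
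\end{enumerate}
\end{questions}

By Theorem~\ref{thm:surf}, the first one is equivalent to Besse's question in dimension $2$.

\end{document}
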